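\documentclass[a4paper,10pt]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remarks}[definition]{Remarks}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\numberwithin{equation}{section}

\begin{document}

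\title{Hypercontractivity for interacting fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the hypercontractive inequalities of Nelson and of Bonami and Beckner to interacting systems. For an Ising ferromagnet on any finite graph, in any external field, conditioning on a set $B$ of spins maps the $L^p$-functions of a disjoint set $A$ contractively into $L^q$ whenever $(p-1)/(q-1) \ge \norm{C_{AB}}^2$. Here $C_{AB}$ is the corresponding block of the zero field two-point function. The numerical constant is optimal. For transfer operators this gives a converse to the theorem of Miclo and Gl\"uck that hyperboundedness implies a spectral gap.

The proof rests on a tensorisation theorem for hypercontractivity which requires no independence and loses no constant.

We also treat the Euclidean $\varphi^4$-fields in dimensions $2$ and $3$: (i) they satisfy Nelson's inequality between arbitrary separated regions, uniformly in both cut-offs, if and only if the susceptibility is bounded; (ii) the optimal exponential rate in the time direction is the mass; (iii) the checkerboard estimate for the free field remains true for these interacting fields.
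\end{abstract}

\maketitle

\section{Introduction}

The \emph{Nelson constant} $\rho(X,Y)$ of two random variables $X$ and $Y$ is the least $\rho \in [0,1]$ such that
\begin{align} \label{eq:nelson}
	\bbE[F(X)G(Y)] \le \norm{F(X)}_{1+s} \norm{G(Y)}_{1+t}
\end{align}
for all measurable $F,G \ge 0$ and all $s,t > 0$ with $st \ge \rho^2$. By duality, this means that $\norm{\bbE[F(X) \mid Y]}_q \le \norm{F(X)}_p$ whenever $1 < p \le q < \infty$ and $p-1 \ge \rho^2(q-1)$. The case $\rho = 1$ is H\"older's inequality, and $\rho = 0$ means independence. For jointly Gaussian vectors, $\rho(X,Y)$ is the largest correlation between linear functions of $X$ and of $Y$ \cite{Nelson}. For independent pairs $(X_i,Y_i)$ of symmetric signs with correlation $\theta \ge 0$ it equals $\theta$ \cite{Bonami, Beckner}. Our first main result shows that the latter bound persists under arbitrary ferromagnetic interactions.

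\begin{theorem} \label{thm:ising}
	Let $\Lambda$ be a finite set, let $J_{xy} \ge 0$ and $h \in \bbR^\Lambda$, and let $\sigma \in \{-1,1\}^\Lambda$ have the law
	\[
		\mu_h(\sigma) \propto \exp\Big( \sum_{\{x,y\}} J_{xy}\sigma_x\sigma_y + \sum_x h_x\sigma_x \Big).
	\]
	Put $C(x,y) = \mu_0(\sigma_x\sigma_y)$. Then all disjoint $A,B \subseteq \Lambda$ satisfy
	\[
		\rho(\sigma_A,\sigma_B) \le \norm{C_{AB}}, \qquad \text{where } C_{AB} = \big(C(x,y)\big)_{x \in A,\, y \in B}.
	\]
\end{theorem}

The norm is the operator norm from $\ell^2(B)$ to $\ell^2(A)$. Nothing is assumed about the graph, the temperature, the field or the sizes of $A$ and $B$. If the graph is a perfect matching between $A$ and $B$ and $h = 0$, the theorem is the Bonami--Beckner inequality, and equality holds.

Our second main result concerns the quantum fields for which hypercontractivity was first used. Let $d \in \{2,3\}$, $\lambda > 0$ and $b \in \bbR$. Let $\Lambda = \eps\bbZ^d/L\bbZ^d$, where $\eps \le 1 \le L$ and $L$ is a multiple of $\eps$. The \emph{$\varphi^4_d$-measure} on $\bbR^\Lambda$ has a density proportional to
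\begin{align} \label{eq:phi4}
	\exp\Big( -\eps^d \sum_{x \in \Lambda} \Big[ \tfrac12 \varphi_x(-\Delta\varphi)_x + \tfrac{\lambda}{4}\varphi_x^4 + \tfrac{b + a_\eps}{2}\varphi_x^2 \Big] \Big).
\end{align}
Here $(\Delta\varphi)_x = \eps^{-2}\sum_{y \sim x}(\varphi_y - \varphi_x)$, and $a_\eps = -3\lambda G_1(0) + 6\lambda^2\eps^d\sum_x G_1(x)^3$ is the usual counterterm, with $G_1(x) = \eps^{-d}(1-\Delta)^{-1}(0,x)$. The \emph{susceptibility} is $\chi = \eps^d\sum_x \bbE[\varphi_0\varphi_x]$.

\begin{theorem} \label{thm:phi4}
	Let $\bar\chi,\delta > 0$. There are $\eps_0,\kappa,K > 0$, depending only on $d$, $\lambda$, $b$, $\bar\chi$ and $\delta$, with the following property. If $\eps \le \eps_0$ and $\chi \le \bar\chi$, then
	\[
		\rho(\varphi_A,\varphi_B)^2 \le 1 - \exp\big(-K e^{-2\kappa \dist(A,B)}\big)
	\]
	for all $A,B \subseteq \Lambda$ with $\dist(A,B) \ge \delta$.
\end{theorem}

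For fixed $L$ the susceptibility stays bounded as $\eps \to 0$, whatever $\lambda$ and $b$ are. It is also bounded in $L$ for all $b$ above the critical value; see \cite[Section~1]{BD}. So the theorem covers every coupling in finite volume, and the whole high temperature phase in infinite volume. Its hypothesis is necessary (Proposition~\ref{prop:optimal}), and its conclusion passes to the continuum (Corollary~\ref{cor:continuum}).

\subsection*{Historical remarks and related literature}

An operator on $L^p$ is \emph{hyperbounded} if it maps into $L^q$ for some $q > p$. In their work on self-coupled Bose fields, Simon and H{\o}egh-Krohn \cite{SHK} asked whether this property forces a spectral gap. Miclo \cite{Miclo} proved that it does for self-adjoint ergodic Markov operators. Gl\"uck \cite{Glueck} showed that every positive, power-bounded and hyperbounded operator over a finite measure space has essential spectral radius below $1$.

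The converse is false in general: consider $f \mapsto \frac12(f + \bbE f)$ on a non-atomic space. This leaves the question which interacting systems are hyperbounded once the volume cut-off is removed. For the free field, \eqref{eq:nelson} between separated regions and the checkerboard estimate are due to Nelson \cite{Nelson} and to Guerra, Rosen and Simon \cite{GRS}. Treating the interaction as a perturbation of the free field gives constants that grow with the volume. For recent perturbation results see \cite{Gross}, and for the $\varphi^4_3$-Hamiltonian on a torus see \cite{BG}.

On $\bbZ^d$, inequalities such as \eqref{eq:nelson} belong to the theory of hypermixing \cite{CK}. They, and the related factorisations of entropy, are known under strong spatial mixing with unspecified constants \cite{DSZ, Cesi, CP}; see also \cite{CCP}. In that qualitative form they apply to the subcritical Ising model, by the correlation inequality of Ding, Song and Sun \cite{DSS}. The closest predecessor of Theorem~\ref{thm:ising} is Peyre's theorem \cite{Peyre}, which bounds the maximal correlation of two random vectors by the norm of a matrix of conditional pairwise correlations. Our Theorem~\ref{thm:tensor} obtains the same bound for the Nelson constant.

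The closest predecessor of Theorem~\ref{thm:phi4} is the logarithmic Sobolev inequality of Bauerschmidt and Dagallier \cite{BD}, which has the same hypothesis. It expresses hypercontractivity of the Langevin dynamics in an auxiliary time, whereas we compare regions of Euclidean space-time. From \cite{BD} we take the idea of combining \cite{DSS} with a flow of added mass and with the skeleton inequalities of Brydges, Fr\"ohlich and Sokal \cite{BFS}.

\subsection*{Techniques, further results and organisation of the paper}

Section~\ref{sec:tensor} contains the tensorisation theorem. We reveal the coordinates of $X$ and $Y$ along a two-dimensional grid and give each cell a share of the exponents $s$ and $t$. The shares are read off from Perron vectors. In Section~\ref{sec:spins} we deduce Theorem~\ref{thm:ising} and the converse to the spectral gap theorem.

For continuum fields, revealing one lattice site at a time is too costly. In Section~\ref{sec:localisation} we observe the field through Gaussian noise instead, on neighbourhoods that shrink to $A$ and to $B$. This is a two-parameter form of stochastic localisation \cite{Eldan, CE}. Such an observation adds mass near $A$ and $B$, and Section~\ref{sec:uniform} shows that this mass screens the two-point function uniformly in $\eps$. Section~\ref{sec:continuum} deals with continuum limits and the checkerboard estimate, and Section~\ref{sec:concluding} lists what we do not prove. The appendix supplies an ultraviolet estimate.

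\subsection*{Preliminaries}

Inequalities between matrices are meant entrywise, and $\norm{\,\cdot\,}$ is the operator norm on $\ell^2$. Note that $0 \le M \le M'$ implies $\norm{M} \le \norm{M'}$. Functions on $\Lambda$, such as the indicator $\one_A$, are identified with diagonal matrices. We write $D(\nu \| \mu)$ for the relative entropy and $\Ent_\mu F = \mu(F\log F) - \mu(F)\log\mu(F)$.

Expanding \eqref{eq:nelson} to second order at $F = G = 1$ shows that the correlation between any function of $X$ and any function of $Y$ is at most $\rho(X,Y)$.

We use the inequality of Ding, Song and Sun \cite[Corollary~1.3]{DSS} in the following form: in the setting of Theorem~\ref{thm:ising},
\begin{align} \label{eq:dss}
	0 \le \Cov_{\mu_h}(\sigma_x,\sigma_y) \le C(x,y) \qquad \text{for all } h \in \bbR^\Lambda.
\end{align}
Letting entries of $h$ tend to $\pm\infty$, we see that it also holds after conditioning on the values of some of the spins.

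\section{Tensorisation without independence} \label{sec:tensor}

\begin{theorem} \label{thm:tensor}
	Let $X = (X_1,\dots,X_m)$ and $Y = (Y_1,\dots,Y_n)$ be random vectors that take finitely many values. Suppose that, conditionally on any possible value of $(X_1,\dots,X_{i-1},Y_1,\dots,Y_{j-1})$, the pair $(X_i,Y_j)$ has Nelson constant at most $\theta_{ij}$. Then
	\[
		\rho(X,Y) \le \norm{\Theta}, \qquad \text{where } \Theta = (\theta_{ij}).
	\]
\end{theorem}

If the pairs $(X_i,Y_i)$ are independent, $\Theta$ can be taken to be diagonal, and we recover the classical tensorisation property. The proof uses the well-known entropic form of \eqref{eq:nelson}; compare \cite{CC}.

\begin{lemma} \label{lem:entropy}
	Let $\mu$ be the law of a pair $(X,Y)$ with finitely many values, and fix $s,t > 0$. Then \eqref{eq:nelson} holds for all $F,G \ge 0$ if and only if
	\begin{align} \label{eq:entropy}
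		\frac{D(\nu_X \| \mu_X)}{1+s} + \frac{D(\nu_Y \| \mu_Y)}{1+t} \le D(\nu \| \mu)
	\end{align}
	for all probability measures $\nu \ll \mu$, where the subscripts denote marginals.
\end{lemma}
\begin{proof}
	Recall that $\log\mu(H) = \max_\nu \big(\nu(\log H) - D(\nu \| \mu)\big)$. Given $\nu$, apply this to $H = FG$, where $F^{1+s}$ and $G^{1+t}$ are the densities of $\nu_X$ and $\nu_Y$. Then \eqref{eq:nelson} yields \eqref{eq:entropy}. Conversely, \eqref{eq:entropy} bounds $\nu(\log FG) - D(\nu \| \mu)$ by
	\[
		\frac{\nu_X(\log F^{1+s}) - D(\nu_X \| \mu_X)}{1+s} + \frac{\nu_Y(\log G^{1+t}) - D(\nu_Y \| \mu_Y)}{1+t},
	\]
	which is at most $\log\norm{F}_{1+s} + \log\norm{G}_{1+t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
	We may assume that $\rho := \norm{\Theta} < 1$ and, by approximation, that all $\theta_{ij}$ are strictly positive. It suffices to prove \eqref{eq:entropy} for $st = \rho^2$. \smallskip

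	(1) By the Perron--Frobenius theorem there are strictly positive vectors $u$ and $v$ with $\Theta v = \rho u$ and $\Theta^{\mathsf T} u = \rho v$. Put
	\[
		s_{ij} = \frac{s\,\theta_{ij}v_j}{\rho\, u_i}, \qquad t_{ij} = \frac{t\,\theta_{ij}u_i}{\rho\, v_j}.
	\]
	Then $s_{ij}t_{ij} = \theta_{ij}^2$, $\sum_j s_{ij} = s$ and $\sum_i t_{ij} = t$. Define the partial sums $\xi_{ij} = \sum_{k > j} s_{ik}$ and $\eta_{ij} = \sum_{k > i} t_{kj}$. \smallskip

	(2) Fix $\nu \ll \mu$. Let $D_{ij}$ be the relative entropy of the marginals of $\nu$ and $\mu$ on $(X_1,\dots,X_i,Y_1,\dots,Y_j)$, and set
	\[
		\alpha_{ij} = D_{ij} - D_{i-1,j}, \qquad \beta_{ij} = D_{ij} - D_{i,j-1}, \qquad
		I_{ij} = \alpha_{i,j-1} - \alpha_{ij} = \beta_{i-1,j} - \beta_{ij}.
	\]
	The $\alpha_{ij}$ and $\beta_{ij}$ are non-negative, and $\sum_{i,j} I_{ij} = D_{m0} + D_{0n} - D_{mn}$.

	Let $\sigma,\tau > 0$ with $\sigma\tau = \theta_{ij}^2$. Apply Lemma~\ref{lem:entropy} to the conditional laws of $(X_i,Y_j)$ given the earlier coordinates, and average over these coordinates with respect to $\nu$. The chain rule gives
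	\[
		\frac{\alpha_{i,j-1}}{1+\sigma} + \frac{\beta_{i-1,j}}{1+\tau} \le D_{ij} - D_{i-1,j-1} = \alpha_{i,j-1} + \beta_{i-1,j} - I_{ij}.
	\]
	With $\ell(x) = x/(1+x)$, this reads
	\begin{align} \label{eq:cell}
		I_{ij} \le \ell(\sigma)\,\alpha_{i,j-1} + \ell(\tau)\,\beta_{i-1,j}.
	\end{align}

	(3) We claim that
	\begin{align} \label{eq:telescope}
		I_{ij} + \ell(\xi_{ij})\alpha_{ij} + \ell(\eta_{ij})\beta_{ij} \le \ell(\xi_{i,j-1})\alpha_{i,j-1} + \ell(\eta_{i-1,j})\beta_{i-1,j}.
	\end{align}
	Abbreviate $\xi = \xi_{ij}$ and $\eta = \eta_{ij}$. The left hand side equals $cI_{ij} + \ell(\xi)\alpha_{i,j-1} + \ell(\eta)\beta_{i-1,j}$, where
	\[
		c = 1 - \ell(\xi) - \ell(\eta) = \frac{1 - \xi\eta}{(1+\xi)(1+\eta)}.
	\]
	This number is positive because $\xi\eta \le st < 1$. We use \eqref{eq:cell} with $\sigma = s_{ij}\frac{1+\eta}{1+\xi}$ and $\tau = t_{ij}\frac{1+\xi}{1+\eta}$. For this choice,
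	\[
		c\,\ell(\sigma) = \frac{(1-\xi\eta)\,s_{ij}}{(1+\xi)\big(1+\xi+s_{ij}(1+\eta)\big)}
		\le \frac{s_{ij}}{(1+\xi)(1+\xi+s_{ij})} = \ell(\xi_{i,j-1}) - \ell(\xi).
	\]
	In the same way $c\,\ell(\tau) \le \ell(\eta_{i-1,j}) - \ell(\eta)$, and \eqref{eq:telescope} follows. \smallskip

	(4) Sum \eqref{eq:telescope} over $i$ and $j$. The terms with $\alpha$ telescope in $j$, and those with $\beta$ telescope in $i$. Since $\xi_{i0} = s$, $\eta_{0j} = t$ and $\xi_{in} = \eta_{mj} = 0$, we obtain
	\[
		D_{m0} + D_{0n} - D_{mn} \le \ell(s)D_{m0} + \ell(t)D_{0n}.
	\]
	This is \eqref{eq:entropy}.
\end{proof}

\section{Hypercontractivity for spin systems} \label{sec:spins}

\subsection{Ferromagnets}

For a single pair we use Birkhoff's contraction coefficient. The fixed point argument below is familiar from the computation of matrix norms \cite{GHT}.

\begin{lemma} \label{lem:birkhoff}
	Let $(X,Y)$ have a strictly positive law $\mu$ on a finite product set. Then
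	\[
		\rho(X,Y) \le \theta := \tanh\Big( \frac14 \max_{x,x',y,y'} \log\frac{\mu(x,y)\mu(x',y')}{\mu(x,y')\mu(x',y)} \Big).
	\]
\end{lemma}
\begin{proof}
	For $F > 0$ put $\osc F = \log(\max F/\min F)$, the distance from $F$ to the constants in Hilbert's projective metric. By Birkhoff's theorem \cite{Birkhoff}, the positive matrices $G \mapsto \bbE[G \mid X]$ and $F \mapsto \bbE[F \mid Y]$ contract this metric by the factor $\theta$. They also fix the constants.

	Let $st > \theta^2$, and let $F,G \ge 0$ maximise $\bbE[FG]$ subject to $\norm{F}_{1+s} = \norm{G}_{1+t} = 1$. By the case of equality in H\"older's inequality, $F^s$ is proportional to $\bbE[G \mid X]$ and $G^t$ to $\bbE[F \mid Y]$. Hence $F,G > 0$, and we have $s\osc F \le \theta\osc G$ and $t\osc G \le \theta\osc F$. So $F$ and $G$ are constant, and the maximum is $1$. The case $st = \theta^2$ follows by continuity.
\end{proof}

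Together with Theorem~\ref{thm:tensor}, this bounds the Nelson constant of any finite spin system with positive weights in terms of conditional cross ratios. For ferromagnets the bound is explicit.

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
	Let $x \in A$ and $y \in B$, and condition on the values of some other spins. The law of $(\sigma_x,\sigma_y)$ is then proportional to $\exp(k\sigma_x\sigma_y + a\sigma_x + a'\sigma_y)$ for some $k,a,a' \in \bbR$. Changing $h_x$ and $h_y$ shifts $a$ and $a'$ and leaves $k$ unchanged. For the field which makes $a = a' = 0$, the covariance of the two spins is $\tanh k$. Hence $0 \le \tanh k \le C(x,y)$ by \eqref{eq:dss}.

	For any $a$ and $a'$ the largest cross ratio is $e^{4k}$. By Lemma~\ref{lem:birkhoff}, the conditional Nelson constant is thus at most $C(x,y)$. Now apply Theorem~\ref{thm:tensor}.
\end{proof}

\begin{remarks}
	(a) For $h = 0$, linear test functions give the two-sided estimate
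	\[
		\norm{C_{AB}}/\norm{C} \le \rho(\sigma_A,\sigma_B) \le \norm{C_{AB}}.
	\]

	(b) Let $\sigma'$ arise from $\sigma$ by flipping each spin independently with probability $(1-\theta)/2$, where $0 \le \theta < 1$. Then $(\sigma,\sigma')$ is again a ferromagnet, so $\rho(\sigma,\sigma') \le \theta\norm{C}$. This is a Bonami--Beckner inequality for correlated bits.

	(c) Taking $s = t$ in \eqref{eq:entropy}, we obtain for every $F \ge 0$ that
	\[
		\big(1 - \norm{C_{AB}}\big)\Ent F \le \bbE\Ent(F \mid \sigma_A) + \bbE\Ent(F \mid \sigma_B).
	\]
	In contrast to the factorisation in \cite{Cesi}, no uniform bound on the density of $(\sigma_A,\sigma_B)$ with respect to the product of its marginals is needed.
\end{remarks}

\subsection{Transfer operators}

Consider the nearest neighbour Ising model on $\bbZ^d$ in zero field, at a temperature where the Gibbs measure is unique. Let $C$ be its two-point function and $\chi = \sum_x C(0,x)$. The restrictions $\sigma^{(n)}$ of $\sigma$ to the hyperplanes $\{x_1 = n\}$ form a stationary reversible Markov chain \cite{Foellmer}. Let $P$ be its transition operator, and let $\lambda_*$ be the norm of $P$ on the $L^2$-functions of mean zero.

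\begin{corollary} \label{cor:transfer}
	The following assertions are equivalent.
	\begin{enumerate}[\upshape (i)]
		\item Some power of $P$ maps $L^2$ into $L^q$ for some $q > 2$.
		\item $\lambda_* < 1$.
		\item $\chi < \infty$.
	\end{enumerate}
	If they hold, then $\lambda_*^n \le \rho(\sigma^{(0)},\sigma^{(n)}) \le \chi\lambda_*^n$ for all $n \ge 1$.
\end{corollary}

By \cite{ABF}, assertion (iii) holds precisely above the critical temperature.

\begin{proof}
	If (i) holds, $P$ has essential spectral radius below $1$ by \cite[Theorem~1.1]{Glueck}. The Gibbs measure is mixing, so $P$ has no unimodular eigenvalue on the functions of mean zero. As $P$ is self-adjoint, (ii) follows. If (ii) holds, then $C(0,ne_1) \le \lambda_*^n$. This gives (iii), because $C(0,x) \le C(0,\norm{x}_\infty e_1)$ by \cite{MMS}.

	Assume (iii), and let $C^{(n)}$ be the block of $C$ between $\{x_1 = 0\}$ and $\{x_1 = n\}$. In boxes with free boundary conditions the two-point function is at most $C$. Applying Theorem~\ref{thm:ising} to local functions and passing to the limit, we get
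	\[
		\rho(\sigma^{(0)},\sigma^{(n)}) \le \norm{C^{(n)}} \le \sum_{x_1 = n} C(0,x).
	\]
	The sum tends to $0$, which proves (i). Applying $P^n$ to linear functions of the spins gives $\norm{C^{(n)}} \le \lambda_*^n\norm{C^{(0)}} \le \chi\lambda_*^n$. Finally, $\lambda_*^n$ is the maximal correlation of $\sigma^{(0)}$ and $\sigma^{(n)}$, which yields the lower bound.
\end{proof}

\section{Hypercontractivity via stochastic localisation} \label{sec:localisation}

Let $\Lambda$ be a finite set, let $g > 0$, and let $Q$ be a symmetric matrix whose off-diagonal entries are non-positive. For $V \in [0,\infty)^\Lambda$ and $h \in \bbR^\Lambda$ consider the probability measure
\begin{align} \label{eq:general}
	\mu_{V,h}(\mathrm{d}\phi) \propto \exp\Big( -\tfrac12\phi\cdot(Q+V)\phi - g\sum_x\phi_x^4 + h\cdot\phi \Big) \dx\phi.
\end{align}
Let $C_V$ be the covariance matrix of $\mu_{V,0}$. By the Simon--Griffiths approximation \cite{SG}, inequality \eqref{eq:dss} carries over to these measures: the covariance matrix of $\mu_{V,h}$ lies between $0$ and $C_V$ for every $h$ \cite[Proposition~2.4]{BD}.

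\begin{theorem} \label{thm:localisation}
	Let $(A_r)_{r \ge 0}$ and $(B_s)_{s \ge 0}$ be decreasing families of subsets of $\Lambda$ with $A_r \supseteq A$ and $B_s \supseteq B$. Put $V_r = \int_0^r \one_{A_\tau}\dx\tau$, $W_s = \int_0^s \one_{B_\tau}\dx\tau$ and
	\[
		\Gamma = \int_0^\infty\!\!\int_0^\infty \norm{\one_{A_r}C_{V_r+W_s}\one_{B_s}}^2 \dx r \dx s.
	\]
	Then $\rho(\phi_A,\phi_B)^2 \le 1 - e^{-\Gamma}$ under $\mu_{0,h}$, for every $h$.
\end{theorem}

The form of the bound is the natural one. For two standard Gaussians with correlation $\theta$, and $A_r = A$, $B_s = B$, the same double integral equals $-\log(1-\theta^2)$.

\begin{proof}
	We may assume that $\Gamma < \infty$. Let $\gamma(s)$ denote the inner integral.

	We recall some standard facts from filtering theory; see for instance \cite{EM}. Let $\phi$ have the law $\mu_{U,k}$, let $Z$ be an independent Brownian motion in $\bbR^\Lambda$, and let $\mathrm{d}Y_s = \one_{B_s}(\phi\dx s + \mathrm{d}Z_s)$ with $Y_0 = 0$. The conditional law of $\phi$ given $(Y_\tau)_{\tau \le s}$ is $\pi_s = \mu_{U+W_s,\,k+Y_s}$. There is a Brownian motion $\tilde Z$ such that, for polynomially bounded $f$,
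	\begin{align} \label{eq:filter}
		\mathrm{d}\pi_s(f) = \one_{B_s}\Cov_{\pi_s}(f,\phi)\cdot\mathrm{d}\tilde Z_s.
	\end{align}
	Since $Y_s/s \to \phi$ on $B$, the path $Y$ determines $\phi_B$. The same facts hold for the family $(A_r)$. \smallskip

	(1) Fix $s$, a measure $\nu = \mu_{W_s,k}$ and a bounded function $F \ge 0$ of $\phi_A$. We show that
	\begin{align} \label{eq:reverse}
		\big|\one_{B_s}\Cov_\nu(F,\phi)\big|^2 \le 2\gamma(s)\,\nu(F)\Ent_\nu F.
	\end{align}
	Observe $\phi \sim \nu$ along the family $(A_r)$, and let $\nu_r$ be the conditional laws. For a vector $u$ supported in $B_s$, consider the martingale $M_r = \nu_r(u\cdot\phi)$. The covariance matrix of $\nu_r$ lies between $0$ and $C_{V_r+W_s}$. By \eqref{eq:filter}, the total quadratic variation of $M$ is therefore at most $\gamma(s)|u|^2$, and so $\log\bbE e^{M_\infty - M_0} \le \gamma(s)|u|^2/2$. The observed path determines $F$, so the variational formula for the entropy gives
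	\[
		\Cov_\nu(F,u\cdot\phi) = \bbE[F\,(M_\infty - M_0)] \le \Ent_\nu F + \tfrac12\gamma(s)|u|^2\nu(F).
	\]
	Optimising over $u$ yields \eqref{eq:reverse}. \smallskip

	(2) Let $1 < p \le q$ with $p - 1 \ge (1-e^{-\Gamma})(q-1)$, and put
	\[
		p_s = q - (q-p)\exp\Big(\int_0^s\gamma(\tau)\dx\tau\Big).
	\]
	Then $1 \le p_s \le q$ and $p_s' = -(q-p_s)\gamma(s)$. Observe $\phi \sim \mu_{0,h}$ along $(B_s)$, with conditional laws $\pi_s$. Let $F$ be a function of $\phi_A$ which lies between two positive constants, and set
	\[
		N_s = \pi_s(F^{p_s}), \qquad
		v_s = \frac{\one_{B_s}\Cov_{\pi_s}(F^{p_s},\phi)}{N_s}, \qquad
		H_s = \frac{\Ent_{\pi_s}F^{p_s}}{N_s}.
	\]
	By \eqref{eq:filter} and It\^o's formula, the drift of the bounded process $N_s^{q/p_s}$ is
	\[
		\frac{q}{p_s^2}\,N_s^{q/p_s}\Big( p_s'H_s + \frac{q-p_s}{2}|v_s|^2 \Big).
	\]
	According to \eqref{eq:reverse} we have $|v_s|^2 \le 2\gamma(s)H_s$, so the drift is non-positive. Hence $\bbE[\pi_s(F)^q] \le \bbE[N_s^{q/p_s}] \le \norm{F}_p^q$. We let $s \to \infty$ and use that the path determines $\phi_B$. Jensen's inequality then gives $\norm{\bbE[F \mid \phi_B]}_q \le \norm{F}_p$. General $F$ are obtained by approximation.
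\end{proof}

\section{Uniform estimates for the \texorpdfstring{$\varphi^4$}{phi4}-field} \label{sec:uniform}

Under \eqref{eq:phi4}, the rescaled field $\phi = \eps^{d/2}\varphi$ has the law $\mu_{0,0}$ from \eqref{eq:general}, with $Q = -\Delta + b + a_\eps$ and $g = \lambda\eps^{-d}/4$. We write $C_r$ for $C_V$ if $V$ is the constant $r$. Thus $\chi = \sum_x C_0(0,x)$. We denote the Euclidean distance on the torus by $|x-y|$, and we put $R = \eps^{-2}$. The letters $c$ and $K$ stand for positive constants that may change from line to line and never depend on $\eps$ or $L$.

A \emph{weight} is an even subadditive function $w \ge 0$ on $\Lambda$. Let $\norm{M}_w$ be the largest among the row and column sums of the matrix $|M(x,y)|e^{w(x-y)}$. This norm is submultiplicative and invariant under transposition. With $w(A,B) = \min\{w(x-y) : x \in A,\, y \in B\}$, Schur's test gives
\begin{align} \label{eq:schur}
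	\norm{\one_A M\one_B} \le e^{-w(A,B)}\norm{\one_A M\one_B}_w.
\end{align}
We shall deduce Theorem~\ref{thm:phi4} from the following more precise result.

\begin{theorem} \label{thm:weighted}
	Let $\bar\chi,\delta > 0$ and $\kappa_0 \ge 0$. There are $\eps_0,K > 0$, depending only on these numbers and on $d,\lambda,b$, with the following property. If $\eps \le \eps_0$ and $w$ is a weight with $w(x) \le \kappa_0|x|$ and $\norm{C_0}_w \le \bar\chi$, then
	\[
		\rho(\varphi_A,\varphi_B)^2 \le 1 - \exp\big(-Ke^{-2w(A,B)}\big) \qquad \text{whenever } \dist(A,B) \ge \delta.
	\]
	The same bound holds if an arbitrary external field is added to \eqref{eq:phi4}.
\end{theorem}

\subsection{Screening}

We need three facts about $C_V$. First, the inequalities of Griffiths and of Lebowitz \cite{Lebowitz, SG} give
\begin{align} \label{eq:lebowitz}
	0 \le -\frac{\partial C_V(x,y)}{\partial V(z)} = \tfrac12\Cov_{\mu_{V,0}}(\phi_x\phi_y,\phi_z^2) \le C_V(x,z)\,C_V(z,y).
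\end{align}
In particular, $C_V$ decreases as $V$ increases.

Second, for $x \ne y$, integration by parts gives $((Q+V)C_V)(x,y) = -4g\,\mu_{V,0}(\phi_x^3\phi_y)$, which is non-positive by Griffiths' inequality. We have $a_\eps \ge -K/\eps$ by \eqref{eq:green}, so $2dR + b + a_\eps \ge 0$ for small $\eps$. Hence
\begin{align} \label{eq:heavy}
	V(x)\,C_V(x,y) \le R\sum_{x' \sim x}C_V(x',y) \qquad (x \ne y).
\end{align}

Third, Proposition~\ref{prop:uv} in the appendix provides $r_0,c_0,K_0 > 0$, depending only on $d,\lambda,b$, such that
\begin{align} \label{eq:uv}
	\sum_x C_r(0,x)\,e^{c_0\sqrt r\,|x|} \le K_0/r \qquad (r_0 \le r \le R).
\end{align}

Now take the data of Theorem~\ref{thm:weighted}. Choose $r_1 \ge \max(r_0,1)$ such that $r_1^{-1/4} \le \delta/3$ and $c_0\sqrt{r_1} \ge 2\kappa_0$, and let $\eps$ be so small that $R \ge 2r_1$. For $A \subseteq \Lambda$ we define
\begin{align} \label{eq:schedule}
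	A_r = \begin{cases}
		\{x : \dist(x,A) \le \max(r,r_1)^{-1/4}\} & \text{if } 0 \le r \le R, \\
		A & \text{if } r > R,
	\end{cases}
\end{align}
and $V_r = \int_0^r \one_{A_\tau}\dx\tau$. Note that $V_r = r$ on $A$, and that $A_R$ contains all neighbours of $A$. The set $A_r$ shrinks much more slowly than the correlation length $r^{-1/2}$ at mass $r$, and this leads to the following estimate.

\begin{lemma} \label{lem:screening}
	There is a function $\omega(r) = Ke^{-cr^{1/4}}$, depending only on $d$, $\lambda$, $b$, $\bar\chi$, $\delta$ and $\kappa_0$, such that
	\[
		\norm{\one_{A_r}C_{V_r}\one_{\Lambda\setminus A_0}}_w \le \omega(r) \qquad (0 \le r \le R).
	\]
\end{lemma}
\begin{proof}
	For $r \le 2r_1$ we use the bound $\bar\chi$. Let $r > 2r_1$, and put $n = r/2$ and $S = \Lambda\setminus A_n$. For $0 \le \tau \le n$ set
	\[
		U_\tau = n\one_{A_n} + \tau\one_S, \qquad M_\tau = \one_{A_r}C_{U_\tau}\one_S.
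	\]
	Since $V_r \ge U_0$ and $\Lambda\setminus A_0 \subseteq S$, it suffices to estimate $\norm{M_0}_w$.

	The mass $U_n$ is the constant $n$, and $\dist(A_r,S) \ge (2^{1/4}-1)r^{-1/4}$. As $w(x) \le \frac12c_0\sqrt n\,|x|$, estimate \eqref{eq:uv} gives $\norm{M_n}_w \le Ke^{-cr^{1/4}}$. Next, $U_\tau \ge \tau$, so \eqref{eq:lebowitz} implies
	\[
		0 \le -\partial_\tau M_\tau \le \one_{A_r}C_{U_\tau}\one_S C_{U_\tau}\one_S \le M_\tau C_\tau.
	\]
	By Gronwall's lemma, $\norm{M_0}_w \le \norm{M_n}_w\exp\big(\int_0^n\norm{C_\tau}_w\dx\tau\big)$. The integrand is at most $\bar\chi$ for $\tau \le r_1$ and at most $K_0/\tau$ for $\tau \ge r_1$. So the exponential grows at most polynomially in $r$, and it is absorbed by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
	Define $(A_r)$ and $(B_s)$ by \eqref{eq:schedule}. The sets $A_0$ and $B_0$ are disjoint, and $w(A_0,B_0) \ge w(A,B) - \kappa_0\delta$. Put $k(r,s) = \norm{\one_{A_r}C_{V_r+W_s}\one_{B_s}}$.

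	For $r,s \le R$ we can drop either $V_r$ or $W_s$ and apply Lemma~\ref{lem:screening}. Together with \eqref{eq:schur} this gives
	\[
		k(r,s)^2 \le Ke^{-2w(A,B)}\,\omega(r)\,\omega(s).
	\]
	For $r > R$ we apply \eqref{eq:heavy} at each $x \in A$. The adjacency matrix has norm $2d$, so $k(r,s) \le (2dR/r)\,k(R,s)$. The same holds in the variable $s$. Therefore
	\[
		\Gamma \le Ke^{-2w(A,B)}\Big( \int_0^R\omega(r)\dx r + 4d^2R\,\omega(R) \Big)^2.
	\]
	The bracket is bounded uniformly in $R$, so Theorem~\ref{thm:localisation} completes the proof.
\end{proof}

\subsection{Bounded susceptibility}

Theorem~\ref{thm:phi4} follows from Theorem~\ref{thm:weighted} and the next lemma. Its proof adapts the Simon--Lieb argument \cite{Simon, Lieb} so that the constants do not depend on $\eps$.

\begin{lemma} \label{lem:decay}
	There are $\eps_0,\kappa > 0$, depending only on $d,\lambda,b,\bar\chi$, such that $\eps \le \eps_0$ and $\chi \le \bar\chi$ imply $\sum_x C_0(0,x)e^{\kappa|x|} \le 4\bar\chi$.
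\end{lemma}
\begin{proof}
	We use Lemma~\ref{lem:screening} with $w = 0$ and $\delta = 1$, and we let $\eps < 1/6$. For an integer $n \ge 1$ consider the shell $A = \{x : n \le |x| < n+\eps\}$. The neighbourhoods $A_0$ of different shells are disjoint and do not contain $0$. Given an integer $N$, we can thus choose $n \le N$ such that $\sum_{z \in A_0}C_0(0,z) \le \bar\chi/N$. Taking the geometric mean with the bound of Lemma~\ref{lem:screening}, we get
	\begin{align} \label{eq:shell}
		\sum_{z \in A_r}C_{V_r}(0,z) \le \sqrt{\bar\chi\,\omega(r)/N} \qquad (r \le R).
	\end{align}

	Let $|y| \ge n + \eps$. Every lattice path from $0$ to $y$ meets $A$. As $r \to \infty$, the field is forced to vanish on $A$, so the two sides become independent and $C_{V_r}(0,y) \to 0$. Hence \eqref{eq:lebowitz} gives
	\[
		C_0(0,y) \le \int_0^\infty\sum_{z \in A_r}C_{V_r}(0,z)\,C_{V_r}(z,y)\dx r.
	\]
	For $r \le R$ we bound the second factor by $C_0(z,y)$. For $r > R$ we first apply \eqref{eq:heavy} at $z$ to both factors, and then decrease the mass to $V_R$ in the first factor and to $0$ in the second. The result is an inequality $C_0(0,y) \le \sum_z k(z)C_0(z,y)$, where $k \ge 0$ is supported in $A_0$ and does not depend on $y$. By \eqref{eq:shell},
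	\[
		\sum_z k(z) \le \sqrt{\bar\chi/N}\,\Big( \int_0^R\sqrt{\omega(r)}\dx r + 4d^2R\sqrt{\omega(R)} \Big).
	\]
	We fix $N$, independently of $\eps$ and $L$, such that this is at most $1/4$. With $\kappa = (\log 2)/(N+1)$, the finite sum $\Sigma = \sum_y C_0(0,y)e^{\kappa|y|}$ then satisfies $\Sigma \le 2\bar\chi + \Sigma/2$.
\end{proof}

\subsection{Optimality}

In this subsection $1/\eps$ is an integer and $L \ge 4$ is an even integer. For $j \in \bbZ/L\bbZ$ let $S_j = \{x : j \le x_1 < j+1\}$, and let $|j|$ be the distance from $j$ to $0$.

\begin{proposition} \label{prop:optimal}
	\begin{enumerate}[\upshape (a)]
		\item Suppose that $\rho(\varphi_A,\varphi_B) \le \rho_0 < 1$ whenever $\dist(A,B) \ge 1$. Then $\chi \le 5(1-\rho_0)^{-2}$.
		\item For every $\kappa \ge 0$ we have
		\[
			\sum_x C_0(0,x)e^{\kappa|x_1|} \le e^\kappa\chi\sum_j e^{\kappa|j|}\rho(\varphi_{S_0},\varphi_{S_j}).
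		\]
	\end{enumerate}
\end{proposition}
\begin{proof}
	Put $F_j = L^{(1-d)/2}\eps^d\sum_{x \in S_j}\varphi_x$. Then $\Cov(F_0,F_j)$ is the average of $\sum_{y \in S_j}C_0(x,y)$ over $x \in S_0$. These numbers are non-negative and add up to $\chi$. In particular $\Cov(F_0,F_j) \le \chi\,\rho(\varphi_{S_0},\varphi_{S_j})$, which gives (b).

	For (a) we use the infrared bound \cite{FSS}, which states that $C_0 \le (-\Delta)^{-1}$ as quadratic forms on the functions of mean zero. It gives $\Var(F_0 - F_2) \le 3$, and hence $2(1-\rho_0)\Var F_0 \le 3$. Let $T_k$ be the set of points at distance exactly $k$ from $S_0$. The restrictions of $\varphi$ to $S_0,T_1,\dots,T_{|j|-1},S_j$ form a Markov chain, and maximal correlations are submultiplicative along Markov chains. So $\Cov(F_0,F_j) \le \rho_0^{|j|-1}\Var F_0$ for $j \ne 0$. Summing over $j$ proves (a).
\end{proof}

Consider a sequence of such cut-offs with $\eps \to 0$ and bounded susceptibility. Define its \emph{mass} $m$ as the supremum of all $\kappa$ for which $\sum_x C_0(0,x)e^{\kappa|x_1|}$ remains bounded. By Lemma~\ref{lem:decay} we have $m > 0$. For each $\kappa < m$, Theorem~\ref{thm:weighted} with $w(x) = \kappa|x_1|$ gives $\rho(\varphi_A,\varphi_B) \le Ke^{-\kappa T}$ for sets that are separated by $T \ge 1$ in the $x_1$-direction. By Proposition~\ref{prop:optimal}(b), such a bound fails for each $\kappa > m$. So the optimal rate is the mass, just as for the free field.

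\section{Continuum limits and the checkerboard estimate} \label{sec:continuum}

We extend $\varphi$ periodically and put $\varphi(f) = \eps^d\sum_{x \in \eps\bbZ^d}f(x)\varphi_x$ for $f \in C_c^\infty(\bbR^d)$. Let $\nu$ be a limit of these fields, in the sense of finite-dimensional distributions, along a sequence with $\eps \to 0$, $L \to \infty$ and $\chi \le \bar\chi$. For an open set $A$ we now write $\varphi_A$ for the family of all $\varphi(f)$ with $f$ supported in $A$.

\begin{corollary} \label{cor:continuum}
	The bound of Theorem~\ref{thm:phi4} holds under $\nu$ for all open sets $A,B \subseteq \bbR^d$ with $\dist(A,B) \ge \delta$.
\end{corollary}
\begin{proof}
	Let $F$ and $G$ be bounded continuous functions of finitely many of the variables in $\varphi_A$ and $\varphi_B$, respectively. For large $L$ the supports of the test functions have distance at least $\dist(A,B)$ on the torus, so \eqref{eq:nelson} holds for $F$ and $G$ and passes to the limit. Such functions are dense in the relevant $L^p$-spaces.
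\end{proof}

Guerra, Rosen and Simon \cite{GRS} proved the following estimate for the free field. Its point is that the exponent does not depend on the number of factors.

\begin{corollary} \label{cor:checkerboard}
	There is $p < \infty$, depending only on $d,\lambda,b,\bar\chi$, with the following property. If $Z \subseteq \bbZ^d$ is finite and each $F_z$ is a function of the field in the cube $z + (0,1)^d$, then
	\[
		\int\prod_{z \in Z}|F_z|\dx\nu \le \prod_{z \in Z}\norm{F_z}_{L^p(\nu)}.
	\]
\end{corollary}
\begin{proof}
	By H\"older's inequality we may split $Z$ into its intersections with the cosets of $2\bbZ^d$, at the cost of a factor $2^d$ in the exponent. For $j \ge 1$, let $\rho_j$ be the bound on the Nelson constant at distance $2^j - 1$ from Corollary~\ref{cor:continuum}, with $\delta = 1$.

	Two disjoint families of cubes indexed by the same coset of $2^j\bbZ^d$ have distance at least $2^j - 1$. The corresponding products $F$ and $G$ thus satisfy $\norm{FG}_q \le \norm{F}_{q(1+\rho_j)}\norm{G}_{q(1+\rho_j)}$ for every $q \ge 1$. After $d$ bisections, a coset of $2^j\bbZ^d$ is split into cosets of $2^{j+1}\bbZ^d$, and for large $j$ each coset contains at most one point of $Z$. Hence we can take $p = 2^d\prod_{j \ge 1}(1+\rho_j)^d$, which is finite.
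\end{proof}

\section{Concluding remarks} \label{sec:concluding}

\subsection{The prefactor}

For Gaussian fields the Nelson constant coincides with the maximal correlation. Corollary~\ref{cor:transfer} establishes this for the Ising transfer operator only up to the factor $\chi$, and for the $\varphi^4$-field we identify only the exponential rate. We do not know whether the two quantities are equal for every ferromagnet in zero field. Our constants are not uniform as the critical point is approached.

\subsection{Other phases and other interactions}

Theorem~\ref{thm:tensor} applies to arbitrary dependent variables. Its applications above use \eqref{eq:dss}, which compares every external field with the zero field. They therefore give no volume-independent information on pure phases at low temperature, and they do not cover general polynomial interactions.

\appendix

\section{The two-point function at large mass}

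The following estimate is a version, with exponential weights, of the bounds in \cite{BFS} and \cite[Section~4]{BD}. The proof follows the continuity method of \cite{BFS}.

\begin{proposition} \label{prop:uv}
	There are $r_0,c_0,K_0 > 0$, depending only on $d$, $\lambda$ and $b$, such that \eqref{eq:uv} holds.
\end{proposition}
\begin{proof}
	Integrals, $L^p$-norms and convolutions refer to $\eps^d$ times the counting measure, and $\delta_0$ is the unit for convolution. Put $M = \sqrt{1+r}$, so that $1 \le M \le 2/\eps$, and let
	\[
		S(x) = \eps^{-d}C_r(0,x), \qquad G(x) = \eps^{-d}(M^2 - \Delta)^{-1}(0,x), \qquad E = S - G.
	\]
	The skeleton inequalities \cite[(5.12)--(5.13)]{BFS}, in the normalisation of \cite[Section~4.2]{BD}, state that
	\begin{align} \label{eq:skeleton}
		-54\lambda^3\,G*T*S \le E - G*\Pi*S \le 0,
	\end{align}
	where $T = S\cdot(S^2*S^2)$ and $\Pi = 6\lambda^2S^3 - (3\lambda S(0) + a_\eps + b - 1)\delta_0$. \smallskip

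	(1) We collect some bounds on $G$. The continuous time random walk on $\bbZ^d$ has a kernel $p_t$ with $p_t(x) \le K(1+t)^{-d/2}e^{-c\min(|x|^2/t,\,|x|)}$, and its lattice gradient satisfies the same bound with an additional factor $(1+t)^{-1/2}$. We integrate against $e^{-(M\eps)^2t}$, rescale, and sum over periods, using $ML \ge 1$. For a suitable $c_0 > 0$ this gives the standard estimates
	\begin{align} \label{eq:green}
	\begin{split}
		0 \le G(x) &\le KM^{d-2}\big(M(|x|+\eps)\big)^{-d/3}e^{-4c_0M|x|}, \\
		|\nabla G(x)| &\le K(|x|+\eps)^{1-d}e^{-4c_0M|x|}.
	\end{split}
	\end{align}
	For the rest of the proof, $\norm{f}_p$ denotes the $L^p$-norm of $e^{c_0M|x|}f(x)$. The inequalities of H\"older and Young remain true for these norms. From \eqref{eq:green} we get, with constants depending on $p$,
	\[
		\norm{G}_p \le KM^{1-3/p} \quad (1 \le p < 3), \qquad
		\norm{\nabla G}_p \le KM^{2-3/p} \quad (1 \le p < \tfrac32).
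	\]
	We also get $\int G(y)^3|y|^\theta e^{c_0M|y|}\dx y \le KM^{-\theta}$ for $\theta \in \{\frac14,1\}$.

	The difference $G(\cdot - y) - G$ has $\norm{\,\cdot\,}_p$-norm at most $Ke^{c_0M|y|}\min(|y|\norm{\nabla G}_p,\norm{G}_p)$. For $p = 1$ this is at most $Ke^{c_0M|y|}|y|/M$. Interpolating between $p = 5/4$ and $p = 5/2$ gives the bound $Ke^{c_0M|y|}(|y|/M)^{1/4}$ for $p = 2$. So the function $\psi = \int G(y)^3\big(G(\cdot - y) - G\big)\dx y$ satisfies
	\[
		\norm{\psi}_p \le KM^{1-3/p} \qquad (p = 1,2).
	\]
	Finally, $G_1 - G = (M^2-1)\,G_1*G$ is non-negative and positive definite, and its value at $0$ is at most $KM$ by \eqref{eq:green}. Hence $0 \le G_1 - G \le KM$, and $0 \le \int(G_1^3 - G^3) \le KM\int G_1^2 \le KM$. \smallskip

	(2) Put $n = \norm{E}_\infty + M^2\norm{E}_1$. For $p \in \{1,2,\frac52\}$ we have $\norm{E}_p \le nM^{-2/p}$, and thus $\norm{S}_p \le K(1+n)M^{1-3/p}$. It follows that
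	\begin{align*}
		\norm{S^3 - G^3}_1 &\le 3\norm{E}_\infty\big(\norm{S}_2^2 + \norm{G}_2^2\big) \le K(1+n)^3, \\
		\norm{T}_1 &\le \norm{S}_{5/2}^5 \le K(1+n)^5.
	\end{align*}
	By the definition of $a_\eps$ we have $G*\Pi = \beta G + 6\lambda^2\psi + 6\lambda^2G*(S^3 - G^3)$, where
	\[
		\beta = 3\lambda\big(G_1(0) - G(0) - E(0)\big) - 6\lambda^2\int(G_1^3 - G^3) + 1 - b.
	\]
	So $|\beta| \le K(M+n)$. Now \eqref{eq:skeleton} shows that $|E| \le N*S$ for the function
	\[
		N = |\beta|G + 6\lambda^2|\psi| + G*\big(6\lambda^2|S^3 - G^3| + 54\lambda^3T\big),
	\]
	which satisfies $\norm{N}_p \le K\big(M + (1+n)^5\big)M^{1-3/p}$ for $p = 1,2$. We insert this into
	\[
		\norm{E}_1 \le \norm{N}_1\norm{S}_1, \qquad
		\norm{E}_\infty \le \norm{N}_2\norm{G}_2 + \norm{N}_1\norm{E}_\infty,
	\]
	and obtain, for a constant $K_1$,
	\begin{align} \label{eq:bootstrap}
		n \le K_1 + K_1(1+n)^6/M.
	\end{align}

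	(3) Replace $(\lambda,b)$ with $(\tau\lambda,\,1 + \tau(b-1))$ for $\tau \in [0,1]$. Then \eqref{eq:bootstrap} holds with one constant $K_1$ for all $\tau$. The number $n$ depends continuously on $\tau$ and vanishes at $\tau = 0$. If $M \ge (1+3K_1)^6$, then $n \le 3K_1$ implies $n \le 2K_1$, so we have $n \le 2K_1$ at $\tau = 1$. Hence $\norm{S}_1 \le KM^{-2}$, which proves \eqref{eq:uv}.
\end{proof}

\end{document}
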